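\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{MRT}{Marked Rigidity Theorem}
\newtheorem*{DRT}{Deformation Rigidity Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bm}{\mathbf m}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Length Spectrum Rigidity for Finitely Smooth Bunimovich Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
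We consider convex billiard tables without conjugate points that are bounded by flat sides and $C^3$ arcs. We prove that a hyperbolic table of this kind is determined in this class, up to isometry, by the lengths of its periodic orbits marked by their itineraries. No analyticity, symmetry or closeness of the tables is assumed.

For the unmarked length spectrum we prove dynamical spectral rigidity of finitely smooth stadia and squash-type stadia under a nondegeneracy condition. Both theorems apply to every stadium that is $C^4$-close to a circular one.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Notations}

The dynamical form of Kac's question \cite{Kac66} asks whether the lengths of the closed trajectories of a billiard determine the table. For closed surfaces of negative curvature there are two model answers. Guillemin and Kazhdan \cite{GK80} showed that a deformation preserving the lengths of closed geodesics is trivial. Otal \cite{Ot90} and Croke \cite{Cr90} showed that these lengths determine the metric once they are marked by homotopy classes. Neither result needs analyticity or symmetry.

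For billiards, De Simoi, Kaloshin and Wei \cite{dSKW17} proved deformation rigidity of axially symmetric tables near the circle. Among dispersing billiards, De Simoi, Kaloshin and Leguil \cite{dSKL23} recovered generic analytic open tables with symmetries from the marked length spectrum. Finamore and Leguil \cite{FL25} recovered finite horizon Sinai tables from a spectrum enriched by curves that glide along the scatterers.

For focusing hyperbolic billiards the subject starts with Chen, Kaloshin and Zhang \cite{CKZ23}. They proved deformation rigidity of piecewise analytic stadia with fixed flat sides, and of piecewise analytic squash-type stadia with homothetic arcs. Their method shows that the deformation vanishes to infinite order at finitely many points, so it cannot dispense with analyticity. Recently Shi \cite{Shi26} proved infinitesimal rigidity of the circular stadium with sufficiently long flat sides, among symmetric $C^4$ deformations that fix those sides.

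In this paper we prove counterparts of both model theorems for Bunimovich billiards. We work with the following tables.

\medskip\noindent\textbf{Assumption I}

A \emph{table} is a bounded convex domain $\Omega\subset\R^2$ whose boundary is a $C^1$ curve made of $K\ge2$ \emph{arcs} alternating with $K$ \emph{flat sides}. Each arc is $C^3$ and has positive curvature, up to and including its endpoints.

\medskip
The endpoints of the arcs are the \emph{gluing points}. We count them as points of the arcs, so arcs are closed and flat sides are open. A table with $K=2$ is a \emph{squash-type stadium}. It is a \emph{stadium} if its flat sides are opposite sides of a rectangle.

Let $\ell=|\partial\Omega|$, and let $r\in\R$ be the counterclockwise arclength, lifted to the line. The arcs and flat sides lift to consecutive intervals $I_i$, $i\in\Z$, with $I_{i+2K}=I_i+\ell$. Even indices correspond to arcs. The billiard map $F$ is a homeomorphism of
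\[
M=(\R/\ell\Z)\times(-\pi/2,\pi/2)
\]
and preserves the Liouville measure $d\mu=\cos\varphi\,dr\,d\varphi$, of total mass $2\ell$. Here $\sin\varphi$ is the tangential component of the velocity.

We record a trajectory as the sequence $x=(x_k)_{k\in\Z}$ of its lifted collision points, with $0<x_{k+1}-x_k<\ell$. It is \emph{regular} if it avoids the gluing points. Its \emph{code} is the sequence $w=(w_k)$ defined by $x_k\in I_{w_k}$. Codes, and finite words in them, are usually taken up to adding a common multiple of $2K$. Thus the code lists the pieces of the boundary that are hit, and it also gives the direction of each chord that joins an arc to itself. We call $k$ an \emph{arc time} or a \emph{flat time} according to the parity of $w_k$, and we put
\[
\eps(i,k)=(-1)^{\#\{\text{flat times }l\ :\ i<l<k\}}.
\]

\noindent\textbf{Assumption II} (no conjugate points)

Let $x_0,\dots,x_n$ be successive collisions. Suppose that $x_0$ and $x_n$ lie on arcs and that none of $x_1,\dots,x_{n-1}$ is a gluing point. Then, when the trajectory is varied with $x_0$ fixed,
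\begin{equation}\label{ncp}
\eps(0,n)\,\frac{\partial x_n}{\partial x_1}>0 .
\end{equation}

This is the defocusing mechanism in intrinsic form. It says that a beam emitted from a point of an arc, once reflected by an arc, always passes through a focus before it reaches an arc again.

\medskip\noindent\textbf{Assumption III} (hyperbolicity)

Almost every trajectory has a positive Lyapunov exponent.

\medskip
Ergodicity is not required. The usual recipe for hyperbolic tables with focusing arcs \cite{Bun79,Woj86,Don91} yields Assumptions II and III together; see Lemma~\ref{lem:cone}.

The \emph{length spectrum} $\cL(\Omega)$ consists of the positive integer multiples of $\ell$ and of the lengths of all periodic trajectories. The \emph{marked length spectrum} is
\[
\ML(\Omega)=\{(\text{code of }\gamma,\ \text{length of }\gamma):\ \gamma\text{ a regular periodic trajectory}\},
\]
where the code is read over a period of $\gamma$. When two tables are compared, they have the same $K$ and an initial arc has been chosen on each.

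\subsection{Motivation and the Main Results}

The question raised in \cite{CKZ23} is whether two Bunimovich (squash-type) stadia with the same (marked) length spectrum have to be isometric.

\subsubsection{Marked length spectrum}

Our first result answers this question for the marking by codes.

\begin{MRT}
Let $\Omega$ and $\Omega'$ be tables without conjugate points, and let $\Omega$ be hyperbolic. If $\ML(\Omega)=\ML(\Omega')$, then $\Omega$ and $\Omega'$ are isometric.
\end{MRT}

The proof passes through a statement in which no lengths appear. Let $\bm_\Omega$ be the image of $\mu$ in the space of codes.

\begin{theorem}\label{thm:measure}
Let $\Omega$ and $\Omega'$ be tables without conjugate points, and suppose that almost every trajectory of $\Omega$ meets an arc. If $\bm_\Omega=\bm_{\Omega'}$, then $\Omega$ and $\Omega'$ are isometric.
\end{theorem}

By scaling, the frequencies of the finite itineraries determine such a table up to similarity.

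\subsubsection{Dynamical spectral rigidity}

A family $\{\Omega_t\}_{|t|\le1}$ of tables is \emph{continuous} if the arcs have parametrizations that depend continuously on $t$ in the $C^2$ topology. The flat sides are free to move and to turn. A table $\Omega$ is \emph{dynamically spectrally rigid} in a class of tables if every continuous family in the class with $\Omega_0=\Omega$ and $\cL(\Omega_t)=\cL(\Omega)$ consists of tables isometric to $\Omega$.

\medskip\noindent\textbf{Assumption IV} (nondegeneracy)

Along every periodic trajectory that meets both arcs of a squash-type stadium, the second variation \eqref{hess} of the unfolded length is negative definite.

\medskip
Let $\cS$ be the class of squash-type stadia that satisfy Assumptions II and IV. Let $\cS^+\subset\cS$ be the subclass in which \eqref{hess} is negative definite along every periodic trajectory that meets at least one arc.

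\begin{DRT}
Let $\Omega$ be a hyperbolic squash-type stadium.
\begin{itemize}
\item[(i)] If $\Omega\in\cS$, and $\Omega$ has parallel flat sides or is ergodic, then $\Omega$ is dynamically spectrally rigid in $\cS$.
\item[(ii)] If $\Omega\in\cS^+$, then $\Omega$ is dynamically spectrally rigid in $\cS^+$.
\end{itemize}
\end{DRT}

These classes contain open sets of tables. We write $\rho$ for the radius of curvature and $\rho',\rho''$ for its derivatives in arclength.

\begin{theorem}\label{thm:examples}
\begin{itemize}
\item[(a)] Every stadium sufficiently $C^4$-close to a given circular stadium is hyperbolic and belongs to $\cS$.
\item[(b)] Let $\Omega$ be a squash-type stadium with $C^4$ arcs that is sufficiently $C^2$-close to the convex hull of two given discs, neither of which contains the other. If $\rho''\le0$ on the arcs, then $\Omega\in\cS$. If $\rho''<0$, then $\Omega$ is hyperbolic and belongs to $\cS^+$.
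\end{itemize}
\end{theorem}

In particular, for flat sides of any length, every stadium in a $C^4$ neighborhood of the circular stadium is dynamically spectrally rigid in that neighborhood. This answers the first two of the three questions posed in the introduction of \cite{Shi26}, for $C^4$ arcs, without the symmetry and the fixed sides assumed there. The convex hull of two discs is hyperbolic and ergodic \cite{Bun79}, so it is rigid in $\cS$ as well.

Two limits of these results should be noted. Assumption II also constrains trajectories that slide along one arc, and the defocusing condition of \cite{CKZ23} does not. So our theorems do not formally contain the analytic theorems proved there. Also, we claim nothing about the coarser spectrum, considered in \cite{CKZ23}, that keeps only the maximal length for each rotation number.

The proofs have four steps.
\begin{itemize}
\item Crofton's formula expresses a length as an average number of crossings. Without conjugate points, the number of crossings of two trajectories can be read from their codes. This gives a formula for lengths in terms of $\bm_\Omega$, and it shows that trajectories are global maximizers. The counting is in the spirit of Aubry--Mather theory \cite{MF94}.
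\item The measure $\bm_\Omega$ locates the gluing points. We then use a typical trajectory of $\Omega$ as a test configuration in $\Omega'$ and average. The mixed area of $\Omega$ and $\Omega'$ turns out to be at most the area of either table, which forces equality in Minkowski's inequality. This step rests on the Bialy--Mironov form of the length \cite{BM22}, which is linear in the support function. Baranzini, Bialy and Sorrentino \cite{BBS25} used it to compare a table with the disc. Averaging such a comparison over the Liouville measure is an idea of Katok \cite{Kat88}.
\item Cross-ratios of periodic lengths recover $\bm_\Omega$, as in Otal's work \cite{Ot90}. Since not all codes occur, we recover it piece by piece, using the symbolic dynamics of Lima and Matheus \cite{LM18}.
\item Stadia are not structurally stable: under a deformation, a periodic orbit can run into a gluing point and disappear. We show with the Conley index that this does not happen when the length spectrum is preserved. The unmarked problem is thereby reduced to the marked one.
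\end{itemize}

\medskip\noindent\textbf{Plan of the paper:}
Section~\ref{sec:dyn} collects the formulas that we use. Section~\ref{sec:cross} counts crossings. Theorem~\ref{thm:measure} is proved in Section~\ref{sec:measure}, the Marked Rigidity Theorem in Section~\ref{sec:marked}, the Deformation Rigidity Theorem in Section~\ref{sec:deform}, and Theorem~\ref{thm:examples} in Section~\ref{sec:ex}.

\section{The Billiard Dynamics}\label{sec:dyn}

\subsection{Unfolding and the Second Variation}

If the table is reflected in each flat side that a trajectory meets, the path between two successive collisions with arcs becomes straight. We call it a \emph{free segment}.

In this subsection we number only the collisions with arcs. Let $\tau_k$ be the length of the free segment from the $k$-th collision to the next. Let $\eps_k=\pm1$ be the parity of the number of flat collisions on it, and put $d_k=\rho_k\cos\varphi_k$. Displace the $k$-th point by arclength $s_k$, and put $u_k=s_k\cos\varphi_k$. Along a periodic trajectory, the second variation of $\sum\tau_k$ is
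\begin{equation}\label{hess}
H=Q-D,\qquad Q=\sum_k\frac{(u_k+\eps_ku_{k+1})^2}{\tau_k},\qquad D=\sum_k\frac{2u_k^2}{d_k}.
\end{equation}
At a gluing point, $\rho_k$ is the radius of curvature of the arc. A point that moves along a flat side instead contributes nothing to $D$.

A beam that arrives at an arc with its focus at distance $g$ behind leaves with its focus at distance $f$ ahead, where
\begin{equation}\label{mirror}
\frac1g+\frac1f=\frac2d
\end{equation}
(see \cite{CM06}). A beam has a focus inside the $k$-th free segment exactly when $\eps_ks_ks_{k+1}>0$. Hence Assumption II says that a beam emitted from an arc has a focus inside each free segment after the first.

Along a trajectory that avoids the arcs, beams spread at most linearly. So in a hyperbolic table almost every trajectory meets an arc. By recurrence it does so infinitely often in both directions of time.

\subsection{Crofton's Formula}

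Let $\tilde\mu$ be the lift of $\mu$ to $\R\times(-\pi/2,\pi/2)$. We regard it as a shift-invariant measure on trajectories $\xi=(\xi_k)$. We write $\omega$ for the code of $\xi$, and $\tilde\bm$ for the corresponding lift of $\bm=\bm_\Omega$. Let $\tau(y,y')$ be the distance between the boundary points $y$ and $y'$.

\begin{lemma}\label{lem:crofton}
If $y\le y'\le y+\ell$, then
\begin{equation}\label{crofton}
2\tau(y,y')=\ell-\tilde\mu\{\xi:\ (\xi_0-y)(\xi_1-y')<0\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $d\mu=dr\,dp$ with $p=\sin\varphi$. For fixed $\xi_0=r$, the point $\xi_1$ decreases as $p$ increases. The chord from $r$ to $y'$ has $p=-\partial_r\tau(r,y')$. Therefore
\begin{align*}
\tilde\mu\{\xi_0>y,\ \xi_1<y'\}&=\int_y^{y'}(1+\partial_r\tau(r,y'))\,dr=y'-y-\tau(y,y'),\\
\tilde\mu\{\xi_0<y,\ \xi_1>y'\}&=\int_{y'-\ell}^{y}(1-\partial_r\tau(r,y'))\,dr=\ell-(y'-y)-\tau(y,y').\qedhere
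\end{align*}
\end{proof}

A \emph{polygon} is a sequence $y=(y_0,\dots,y_n)$ with $0\le y_{k+1}-y_k\le\ell$. Its length is $\len(y)=\sum\tau(y_k,y_{k+1})$. The step from $k$ to $k+1$ is \emph{level} for the pair $(\xi,y)$ if $\xi_k-y_k$ and $\xi_{k+1}-y_{k+1}$ have the same sign. Let $N(\xi,y)$ be the number of steps that are not level. Summing \eqref{crofton} gives
\begin{equation}\label{croftonsum}
2\len(y)=n\ell-\int N(\xi,y)\,d\tilde\mu(\xi).
\end{equation}

\section{Analysis of Crossings}\label{sec:cross}

Throughout this section $\Omega$ has no conjugate points.

\subsection{The Number of Level Steps}

Let $w$ be the code of a trajectory. A polygon $y$ \emph{follows} $w$ if $y_k\in\overline{I_{w_k}}$ for all $k$. It is \emph{taut} if it cannot be shortened by moving its interior vertices at flat times within their closed sides. A piece of a trajectory is taut, since its free segments are straight.

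\begin{lemma}\label{lem:flat}
Let $y$ be a taut polygon that follows $w$, and let $\xi$ be a regular trajectory with $\xi_l\ne y_l$ for all $l$. Suppose that every $l$ with $i<l<k$ is a flat time with $\omega_l=w_l$. Then $(\xi,y)$ has at most one level step in $[i,k]$.
\end{lemma}

\begin{proof}
We may assume $k-i\ge2$. In each step, the two chords then have one pair of ends on a common closed flat side, and the other ends lie outside that open side. So in a level step the four ends are interlaced on $\partial\Omega$, and the chords intersect.

Suppose that the steps starting at $l$ and at $l'>l$ are level, with intersection points $Z$ and $Z'$. Unfold across the flat sides met at the times $l+1,\dots,l'$. The path of $\xi$ from $Z$ to $Z'$ becomes a segment. The path of $y$ becomes a path with the same ends that passes through $y_{l+1}$. This point is off the segment, because the segment meets the line of that flat side only at $\xi_{l+1}$. So the path of $y$ is strictly longer. Replacing $y_{l+1},\dots,y_{l'}$ by $\xi_{l+1},\dots,\xi_{l'}$ therefore shortens $y$, a contradiction.
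\end{proof}

The next lemma is the nonlinear form of Assumption II.

\begin{lemma}\label{lem:bigon}
Let $x$ and $\xi$ be regular trajectories, with codes $w$ and $\omega$, such that $x_l\neq\xi_l$ for all $l$. Suppose that $\omega_l=w_l$ for $j<l<n$, and that each of $j$ and $n$ is either an arc time of $w$ or a time at which the codes differ. Cut $[j,n]$ into \emph{blocks} at the arc times in its interior. Then at most one block contains no level step of $(\xi,x)$.
\end{lemma}

\begin{proof}
Put $e_l=\sgn(\xi_l-x_l)$. Let $[i,k]$ be a block without level steps, with $k<n$. We show that every later block contains a level step. Exchanging $x$ and $\xi$ if necessary, assume $e_k=1$. The signs $e_i,\dots,e_k$ alternate.

\emph{A path from $x$ to $\xi$.} In each step of the block the two chords are disjoint, and the part of $\Omega$ between them is convex. Unfolding glues these parts into a region bounded by two segments and two convex curves, with angles at most $\pi$ at the four corners. This region is convex. Hence any point between $x_i$ and $\xi_i$ is joined to any point between $x_k$ and $\xi_k$ by a trajectory that meets the same flat sides in between.

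By the hypothesis on $j$, some point $P$ of an arc lies in the closed interval between $x_i$ and $\xi_i$. Deform $x$ into $\xi$ through such trajectories $\eta$ in three stages:
\begin{enumerate}
\item keep $\eta_k=x_k$ and move $\eta_i$ from $x_i$ to $P$;
\item keep $\eta_i=P$ and move $\eta_k$ from $x_k$ to $\xi_k$;
\item keep $\eta_k=\xi_k$ and move $\eta_i$ from $P$ to $\xi_i$.
\end{enumerate}
In stages 1 and 3 the unfolded segment pivots about its end $\eta_k$. So $\eta_i,\dots,\eta_{k-1}$ move with nonzero speed in the alternating directions $e_i,\dots,e_{k-1}$. Thus $\eta_{k-1}$ has negative derivative, and by the law of reflection $\eta_{k+1}$ has positive derivative.

\emph{Propagation.} Let $k<l\le n$. Assume inductively that $\eta_k,\dots,\eta_{l-1}$ stay in the interiors of their pieces during the deformation. Apply \eqref{ncp} with source $\eta_k$ in stages 1 and 3. In stage 2 apply it with source $P$, both to $\eta_k$ and to $\eta_l$. We find that the piecewise $C^1$ function $\eps(k,l)\eta_l$ has positive one-sided derivatives whenever $\eta_l$ lies on an arc. So $\eta_l$ passes each point of an arc at most once, and only in the direction $\eps(k,l)$.

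If $l<n$, the initial and final values of $\eta_l$ lie in the interior of the same piece. Then $\eta_l$ cannot reach an end of that piece, since it could not return. This continues the induction.

If $l$ is an arc time or $l=n$, some point of an arc lies strictly between $x_l$ and $\xi_l$. Hence $e_l=\eps(k,l)$. For a later block $[l,l']$ this gives $e_le_{l'}=(-1)^{l'-l-1}$; when $l=k$ we use $e_k=1$. So the signs do not alternate throughout that block.
\end{proof}

The \emph{future} of a code $w$ is $(w_k)_{k\ge0}$, and its \emph{past} is $(w_k)_{k\le0}$.

\begin{lemma}\label{lem:null}
The trajectories with a given future form a null set. So do those with a given past.
\end{lemma}

\begin{proof}
Suppose that the set $Z\subset M$ with a given future has positive measure. By recurrence this future is periodic, with some period $q$, and $F^qZ\subset Z$. We may assume that $0$ is an arc time, unless there is none. Let $k$ be the next arc time, or let $k=1$ if there is none.

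The points $x_0,x_k$ are coordinates on $Z$, and $Z$ has positive area in these coordinates. By the Lebesgue density theorem, each sign of $(\xi_0-x_0)(\xi_k-x_k)$ occurs on a set of pairs $(x,\xi)\in Z\times Z$ of positive measure. Poincar\'e recurrence for $F^q\times F^q$ then gives, for either sign, a pair on which this sign recurs infinitely often.

If there are arc times, choose the sign $(-1)^k$. By Lemma~\ref{lem:flat} we obtain infinitely many blocks without level steps, contrary to Lemma~\ref{lem:bigon}. If there are none, choose the sign $+1$. We obtain infinitely many level steps, contrary to Lemma~\ref{lem:flat}. For pasts, reverse time.
\end{proof}

\subsection{A Symbolic Formula for the Length}

Given lifted codes $\omega$ and $w$ and a time $k$, let $l\ge k$ be the first time at which $\omega_l\ne w_l$. Put
\[
T_k(\omega,w)=\eps(k-1,l)\,\sgn(\omega_l-w_l).
\]
By Lemma~\ref{lem:null}, for each $w$ these signs are defined for almost every $\omega$. If $\omega_k=w_k$, then $T_k=T_{k+1}$ when $k$ is an arc time, and $T_k=-T_{k+1}$ when $k$ is a flat time. Define
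\begin{equation}\label{Lambda}
\Lambda(w)=\tfrac12\Big(\ell-\tilde\bm\{\omega:\ T_0(\omega,w)\ne T_1(\omega,w)\}\Big).
\end{equation}
Since $2\ell$ is the mass of $\bm$, the function $\Lambda$ depends on the table only through $\bm$. We write $\sigma$ for the shift.

\begin{proposition}\label{prop:length}
Let $x$ be a regular trajectory with code $w$, and let $0$ and $n$ be arc times.
\begin{itemize}
\item[(a)] $\Big|\len(x_0,\dots,x_n)-\sum_{k=0}^{n-1}\Lambda(\sigma^kw)\Big|\le2\ell$.
\item[(b)] Every taut polygon $y=(y_0,\dots,y_n)$ that follows $w$ satisfies $\len(y)\le\len(x_0,\dots,x_n)+2\ell$.
\end{itemize}
\end{proposition}

\begin{proof}
For almost every $\xi$ we have three sequences of signs,
\[
\sgn(\xi_k-x_k),\qquad \sgn(\xi_k-y_k),\qquad T_k(\omega,w).
\]
They coincide at the times when $\omega_k\ne w_k$. Cut $[0,n]$ at these times, and consider one of the resulting intervals. Suppose it has $m$ arc times in its interior, and so consists of $m+1$ blocks. Let $E_x$, $E_y$, $E_T$ count the steps in this interval at which the respective sequence keeps its sign.

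By Lemmas~\ref{lem:flat} and~\ref{lem:bigon}, $E_x\in\{m,m+1\}$ and $E_y\le m+1$. Also $E_T\in\{m,m+1\}$, because $T$ keeps its sign on the step leaving an interior time exactly when that time is an arc time.

If the codes differ at both ends of the interval, the three counts have the same parity. Then $E_T=E_x$ and $E_y\le E_x$. In any case $|E_T-E_x|\le1$ and $E_y\le E_x+1$. An interval of the second kind occurs only next to the time $0$, when $\omega_0=w_0$, or next to the time $n$, when $\omega_n=w_n$. Each of these two events has $\tilde\mu$-measure at most $2\ell$.

Sum over the intervals and integrate in $\xi$. Both claims follow from \eqref{croftonsum} and \eqref{Lambda}.
\end{proof}

Let $w$ be the code of a regular trajectory of period $q$ that meets an arc. Applying (a) to many periods, we find that the length of the trajectory is
\begin{equation}\label{periodic}
L(w)=\sum_{k=0}^{q-1}\Lambda(\sigma^kw).
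\end{equation}

\section{Proof of Theorem~\ref{thm:measure}}\label{sec:measure}

Primes refer to $\Omega'$. Since $\bm=\bm'$, we have $\ell=\ell'$ and $\Lambda=\Lambda'$. Almost every trajectory of either table meets an arc, and has the same code as a regular trajectory of the other table.

\subsection{The Gluing Points}

If $y$ and $y'$ are gluing points, the event in \eqref{crofton} depends only on $(\omega_0,\omega_1)$, up to a null set. So $\bm$ determines all distances between gluing points. After a rigid motion, the two tables therefore have the same gluing points and the same flat sides. In particular, corresponding arcs have the same interval of normal directions.

\subsection{The Mixed Area}

Let $h$ and $h'$ be the support functions of the two tables. Take a regular trajectory $x$ of $\Omega$ whose code $w$ is also the code of a regular trajectory $x'$ of $\Omega'$. Let $0$ and $n$ be arc times.

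Let $X_k\in\partial\Omega$ be the collision points of $x$, let $N_k$ be the outward unit normal at $X_k$, and let $v_k$ be the unit velocity from $X_k$ to $X_{k+1}$. The law of reflection reads $v_{k-1}-v_k=2\cos\varphi_k\,N_k$. Summation by parts gives
\begin{equation}\label{dual1}
\len(x_0,\dots,x_n)=\sum_{k=0}^{n-1}\langle X_{k+1}-X_k,v_k\rangle=\sum_{k=1}^{n-1}2h(N_k)\cos\varphi_k+O(1),
\end{equation}
where $O(1)$ is bounded independently of $x$ and $n$.

We build a polygon $y$ in $\Omega'$ that follows $w$. At an arc time, take the point of the corresponding arc of $\Omega'$ whose normal is $N_k$. This matching of arcs is increasing, so the inequalities $0\le y_{k+1}-y_k\le\ell$ hold. At the flat times, choose the vertices so that $y$ is taut. Every vertex $Y_k$ of $y$ then satisfies $\langle Y_k,N_k\rangle=h'(N_k)$. Hence
\begin{equation}\label{dual2}
\len(y)\ge\sum_{k=0}^{n-1}\langle Y_{k+1}-Y_k,v_k\rangle=\sum_{k=1}^{n-1}2h'(N_k)\cos\varphi_k+O(1).
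\end{equation}

Proposition~\ref{prop:length}(b) in $\Omega'$, followed by Proposition~\ref{prop:length}(a) in both tables, gives
\[
\len(y)\le\len(x'_0,\dots,x'_n)+2\ell\le\len(x_0,\dots,x_n)+6\ell .
\]
By \eqref{dual1} and \eqref{dual2}, the sums of $(h'-h)(N_k)\cos\varphi_k$ between arc times are bounded above. So the Birkhoff average of this function is nonpositive almost everywhere, and
\[
0\ge\int_M(h'-h)(N)\cos\varphi\,d\mu=\frac\pi2\int_{\partial\Omega}(h'-h)(N)\,dr=\pi\big(V(\Omega,\Omega')-|\Omega|\big).
\]
Here $V(\Omega,\Omega')=\frac12\int_{\partial\Omega}h'(N)\,dr$ is the mixed area, which is symmetric in the two tables. Exchanging the tables gives $V(\Omega,\Omega')\le|\Omega'|$ as well.

Minkowski's inequality \cite[Theorem 7.2.1]{Sch14} states that $V(\Omega,\Omega')^2\ge|\Omega|\,|\Omega'|$, with equality only for homothetic domains. Therefore equality holds and $|\Omega|=|\Omega'|$. So $\Omega'$ is a translate of $\Omega$. \qed

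\section{Proof of the Marked Rigidity Theorem}\label{sec:marked}

\subsection{Closing Up Typical Trajectories}

A \emph{loop at $i$} is a word $(w_0,\dots,w_n)$, $n\geq1$, with $w_0\equiv w_n\equiv i \pmod{2K}$. Loops at $i$ are concatenated by identifying the last symbol of one with the first symbol of the next. Repeating a loop gives a periodic code.

\begin{lemma}\label{lem:closing}
Let $\Omega$ be hyperbolic. There are countably many sets $\cW$, each consisting of loops at a single symbol, with the following properties.
\begin{itemize}
\item[(a)] Every concatenation of finitely many loops from one set $\cW$ is the code of a regular periodic trajectory.
\item[(b)] For almost every trajectory there is a set $\cW$ that contains $(w_0,\dots,w_n)$ for infinitely many $n$, and contains $(w_{-n},\dots,w_0)$ for infinitely many $n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cD$ be the union of the boundary of $M$, the fibers over the gluing points, and the images of these fibers under $F^{\pm1}$. On a ball that misses $\cD$, both $w_0 \bmod 2K$ and $w_1-w_0$ are constant. The function $\log\dist(\cdot,\cD)$ is $\mu$-integrable, because $\cD$ is a finite union of curves of finite length.

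Fix $\chi>0$, and let $\mu_\chi$ be the restriction of $\mu$ to the set where the Lyapunov exponent exceeds $\chi$. We use the theorem of Lima and Matheus \cite[Theorem 1.3]{LM18}. As explained after its statement there, it applies to billiards with $C^3$ boundary pieces and provides a lift of the measure. It gives a countable topological Markov shift $(\Sigma,\sigma)$, a H\"older continuous map $\pi:\Sigma\to M$ with $\pi\circ\sigma=F\circ\pi$, and a $\sigma$-invariant measure $\hat\mu$ with $\pi_*\hat\mu=\mu_\chi$. H\"older continuity means that there are $C>0$ and $\lambda\in(0,1)$ such that $\dist(\pi v,\pi v')\le C\lambda^N$ whenever $v_k=v_k'$ for $|k|\le N$.

By the ergodic theorem, almost no orbit approaches $\cD$ exponentially fast. So $\hat\mu$-almost all of $\Sigma$ is covered by countably many sets of the form
\[
E=\{v:\ (v_{-N},\dots,v_N)=b,\ \ \dist(F^k\pi v,\cD)>C\lambda^{N+|k|}\text{ for all }k\in\Z\},
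\]
where $b$ is a fixed word. Let $\cW$ consist of the words $(w_0,\dots,w_n)$ of the points $\pi v$ for which $v\in E$ and $\sigma^nv\in E$. Any two points of $\pi(E)$ lie in a common ball that misses $\cD$, so these are loops at one symbol. Property (b) follows from Poincar\'e recurrence, if we let $\chi$ run through $1,\frac12,\frac13,\dots$.

To prove (a), concatenate the corresponding paths in $\Sigma$ into a periodic path $v^*$. This is possible because the word $b$ appears around both ends of each path. At the $k$-th time of a path $v$ of length $n$, the paths $v^*$ and $v$ agree on a window of radius $N+\min(k,n-k)$. The corresponding points of $M$ are thus within $C\lambda^{N+\min(k,n-k)}$ of each other. This is less than $\dist(F^k\pi v,\cD)$, since $v$ and $\sigma^nv$ both belong to $E$. So $\pi v^*$ is a regular periodic point with the concatenated code.
\end{proof}

\subsection{Cross-Ratios}

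Fix a symbol $i$, and consider lifted codes with $\omega_0=w_0=i$. The sign $T_0(\omega,w)$ defines a total order on their futures. If $k<0$ is the last time at which $\omega_k\ne w_k$, put
\[
S(\omega,w)=\eps(k,0)\sgn(\omega_k-w_k).
\]
This sign defines a total order on their pasts. Both orders are lexicographic, with orientations that depend only on the common part of the two codes. So we may identify the pasts and the futures, with their orders and topologies, with compact subsets of $\R$. By Lemma~\ref{lem:null}, the restriction of $\bm$ to $\{\omega_0=i\}$ becomes a measure on $\R^2$ whose marginals have no atoms. For codes $u$ and $v$, let $R(u,v)$ be the rectangle with opposite corners $u$ and $v$.

\begin{lemma}\label{lem:cr}
Let $\Omega$ have no conjugate points, and let $u_0=v_0=i$. Let $\alpha_n$ be loops that begin with $(u_0,\dots,u_n)$ and end with $(u_{-n},\dots,u_0)$. Let $\beta_n$ be loops related to $v$ in the same way. Suppose that $\alpha_n$, $\beta_n$ and $\alpha_n\beta_n$ are codes of regular periodic trajectories that meet an arc. Then
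\[
\lim_{n\to\infty}\big|L(\alpha_n)+L(\beta_n)-L(\alpha_n\beta_n)\big|=\bm(R(u,v)).
\]
\end{lemma}

\begin{proof}
Let $w$ and $w'$ be codes that agree on $[-q,0]$, with $w_0=i$. Write $T_k=T_k(\omega,w)$ and $T_k'=T_k(\omega,w')$. By \eqref{Lambda},
\[
\Lambda(\sigma^kw)-\Lambda(\sigma^kw')=\frac14\int(T_kT_{k+1}-T_k'T_{k+1}')\,d\tilde\bm(\omega).
\]
Let $-q\le k<0$. The integrand vanishes unless $\omega_k\ne w_k$ and $\omega$ agrees with $w$ on $[k+1,0]$. In that case it equals $S(\omega,w)(T_0-T_0')$. Summing over $k$, we get
\begin{equation}\label{telescope}
\sum_{k=-q}^{-1}\big(\Lambda(\sigma^kw)-\Lambda(\sigma^kw')\big)=\frac14\int_{\{\omega_0=i\}}S_q(\omega,w)\,(T_0-T_0')\,d\tilde\bm .
\end{equation}
Here $S_q=0$ if $\omega$ agrees with $w$ on $[-q,0]$, and $S_q=S$ otherwise.

Apply \eqref{telescope} with $q$ the length of $\alpha_n$, to the periodic codes of $\alpha_n$ and of $\alpha_n\beta_n$, both placed so that $\alpha_n$ ends at time $0$. Apply it again with the roles of $\alpha_n$ and $\beta_n$ exchanged. By \eqref{periodic}, the two left sides add up to $L(\alpha_n)+L(\beta_n)-L(\alpha_n\beta_n)$.

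In the first application, $w$ tends to $u$, and the future of $w'$ tends to that of $v$. In the second, $u$ and $v$ are exchanged. By Lemma~\ref{lem:null} and dominated convergence, the sum of the right sides tends to
\[
\frac14\int_{\{\omega_0=i\}}\big(S(\omega,u)-S(\omega,v)\big)\big(T_0(\omega,u)-T_0(\omega,v)\big)\,d\tilde\bm .
\]
Up to a null set, this integrand is zero outside $R(u,v)$ and is a constant, $4$ or $-4$, inside it.
\end{proof}

\subsection{Recovering the Measure}

\begin{proposition}\label{prop:recover}
Let $\Omega$ and $\Omega'$ have no conjugate points and the same perimeter, and let $\Omega$ be hyperbolic. Let $\kappa\in\{1,2\}$. Suppose that almost every trajectory of $\Omega$ meets at least $\kappa$ different arcs. Suppose also that the code and length of every regular periodic trajectory of $\Omega$ meeting at least $\kappa$ arcs belong to $\ML(\Omega')$. Then $\Omega$ and $\Omega'$ are isometric.
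\end{proposition}

\begin{proof}
Fix a set $\cW$ from Lemma~\ref{lem:closing}. Consider the trajectories that satisfy (b) of that lemma for this $\cW$ and that meet at least $\kappa$ arcs in each direction of time. Let $A$ be the set of their pasts and $B$ the set of their futures. The countably many products $A\times B$ contain $\bm$-almost every code.

Let $u\in A\times B$. Follow a long loop of $\cW$ taken from the future of $u$ by a long loop of $\cW$ taken from its past. This gives loops $\alpha_n$ as in Lemma~\ref{lem:cr}. Given $v\in A\times B$, construct $\beta_n$ in the same way. By Lemma~\ref{lem:closing}(a), the loops $\alpha_n$, $\beta_n$ and $\alpha_n\beta_n$ are realized in $\Omega$. For large $n$ they are also realized in $\Omega'$, with the same lengths.

Lemma~\ref{lem:cr}, applied in both tables, shows that $\nu=\bm-\bm'$ vanishes on every rectangle with corners in $A\times B$. The marginals of $\bm$ and $\bm'$ have no atoms, so the same is true for corners in $\overline A\times\overline B$.

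Let $a<a'$ be points of $\overline A$. The indicator function of $\overline A\cap[a,a']$ is that of $[a,a']$ minus those of countably many disjoint open intervals with ends in $\overline A$. The same holds for $\overline B$. Multiplying these two expressions and integrating, we get
\[
\nu\big((\overline A\cap[a,a'])\times(\overline B\cap[b,b'])\big)=0 .
\]
Hence $\nu$ vanishes on all Borel subsets of $\overline A\times\overline B$.

Thus $\bm'$ agrees with $\bm$ on a set that carries $\bm$, and so $\bm\le\bm'$. The total masses are equal, because the perimeters are. So $\bm=\bm'$, and Theorem~\ref{thm:measure} applies.
\end{proof}

To deduce the Marked Rigidity Theorem we take $\kappa=1$. It remains to check that $\ML(\Omega)$ determines the perimeter.

A periodic trajectory that winds once around the table has length at most $\ell$, and the winding number is visible in the code. Conversely, an inscribed convex $q$-gon of maximal perimeter is such a trajectory, and its length tends to $\ell$ as $q\to\infty$. This trajectory is regular. Indeed, the length is critical at each vertex, and it is a strictly convex function of a vertex that moves along a flat side. So a vertex on a closed flat side could be moved to increase the length. Hence $\ell$ is the supremum of the lengths in $\ML(\Omega)$ with winding number one. \qed

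\section{Proof of the Deformation Rigidity Theorem}\label{sec:deform}

\subsection{Reduction to the Persistence of Periodic Orbits}

As in \cite{dSKW17,CKZ23}, the length spectrum of a table has Lebesgue measure zero. To see this, fix a finite code and extend the boundary pieces slightly. The perimeter of the closed polygon formed by $q$ successive collisions is then a $C^2$ function of two phase variables, and the periodic points are critical points of it. So Sard's theorem applies. In particular, a continuous function from an interval to $\cL(\Omega)$ is constant.

\begin{proposition}\label{prop:persist}
Let $\{\Omega_t\}$ be a continuous family over an interval, all of whose members have the same length spectrum $\cL$. Suppose that one of the following holds:
\begin{itemize}
\item $\kappa=2$ and every $\Omega_t$ belongs to $\cS$;
\item $\kappa=1$, and every $\Omega_t$ belongs to $\cS^+$ and has nonparallel flat sides.
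\end{itemize}
Let $w$ be a periodic code that contains at least $\kappa$ different arcs. If $(w,c)\in\ML(\Omega_t)$ for one $t$, then this holds for all $t$.
\end{proposition}

We first deduce the theorem. The perimeter of $\Omega_t$ is continuous and belongs to $\cL$, so it is constant.

In case (i), almost every trajectory of $\Omega$ meets both arcs. This is clear if $\Omega$ is ergodic. If the flat sides are parallel, consider the component of the velocity along them. It is unchanged at flat collisions, and it changes strictly in one direction at regular collisions with a given arc. By recurrence, almost every trajectory that meets one arc meets the other. Propositions~\ref{prop:persist} and~\ref{prop:recover}, with $\kappa=2$, now give (i).

In case (ii) we may assume, by (i), that the flat sides of $\Omega$ are not parallel. The set of $t$ for which $\Omega_t$ is isometric to $\Omega$ is closed. Near each of its points the flat sides remain nonparallel, so the same two propositions apply with $\kappa=1$. Hence this set is also open, and (ii) follows.

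\subsection{Proof of Proposition~\ref{prop:persist}}

Let $\mathcal T$ be the set of $t$ with $(w,c)\in\ML(\Omega_t)$. A regular trajectory with code $w$ is a nondegenerate critical point of the unfolded length. So it continues to nearby $t$. Its length is continuous and lies in $\cL$, and hence stays equal to $c$. Thus $\mathcal T$ is open. We show that it is closed.

Let $t_n\in\mathcal T$ tend to $t_*$. Passing to a subsequence, the corresponding trajectories converge to a polygon $x^*$ in $\Omega_{t_*}$. No collision becomes grazing in the limit. For in a convex $C^1$ table, if the angle between a chord and the positive tangent tends to $0$ at one collision, it does so at the next, and hence at all of them. This is impossible, since these angles add up to a positive multiple of $\pi$. The limit $\pi$ is excluded by reversing the orientation.

So $x^*$ is a periodic trajectory of length $c$ that meets at least $\kappa$ arcs. If it is regular, then $t_*\in\mathcal T$. We suppose that it passes through a gluing point, and derive a contradiction.

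\medskip\noindent\emph{Step 1: the length function near $x^*$.}
For each collision of $x^*$ with an arc, let $s_k$ be an arclength coordinate on $\partial\Omega_t$. Its origin depends continuously on $t$, and is the collision point when $t=t_*$. If this point is a gluing point, call $k$ a \emph{gluing index}. In that case keep the origin at the gluing point for all $t$, and orient $s_k$ so that $s_k>0$ on the arc. Eliminate the remaining collisions by unfolding.

The length becomes a function $\Phi_t(s)$ on a small closed ball $U$ around $0$. Its gradient is Lipschitz in $s$ and continuous in $(t,s)$. Its critical points are periodic trajectories, so its critical values belong to $\cL$.

Given $s$, let $J$ be the set of gluing indices with $s_k<0$, and let $I$ be the set of all other indices. Write $s=s_I+s_J$ accordingly. With the forms \eqref{hess} of $x^*$, regarded as symmetric matrices in the variables $s$,
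\[
\nabla\Phi_{t_*}(s)=Qs-Ds_I+o(|s|).
\]
Consider the Lipschitz vector field $Y(s)=s_I-s_J$. Its component at a gluing index $k$ is $|s_k|$. We have
\begin{equation}\label{descent}
\langle s_I-s_J,\ Qs-Ds_I\rangle=H(s_I)-Q(s_J).
\end{equation}

We claim that this is negative for $s\ne0$. Since $H$ is negative definite and $Q\ge0$, it can fail only if $s_I=0$ and $Q(s)=0$. A nonzero null vector of $Q$ has no zero entry. So all indices would be gluing indices, with $s_k<0$, and $x^*$ would be reflected only by the two lines that contain the flat sides.

A periodic trajectory of this kind exists only if the lines are parallel, and it is then perpendicular to them. So $\kappa=2$, and $x^*$ goes back and forth between gluing points of different arcs. The equation $Q(s)=0$ says that both points are displaced by the same vector. But the two flat sides extend from these points in opposite directions, so the $s_k$ cannot all be negative. This proves the claim.

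By homogeneity and compactness, after shrinking $U$,
\begin{equation}\label{lyap}
\langle Y,\nabla\Phi_{t_*}\rangle<0\qquad\text{on }U\setminus\{0\}.
\end{equation}

\noindent\emph{Step 2: nearby critical values.}
Shrink $U$ again, and let $t$ be close to $t_*$. Fix a set $J$ of gluing indices, and consider the closed part of $U$ with the corresponding signs. This part is convex, and $\Phi_t$ is $C^2$ on it.

If $J$ is not the set of all indices, the right side of \eqref{descent} is a negative definite form in $s$. The Hessian of $\Phi_t$ on this part is close to that at $(t_*,0)$. So the Hessian is nondegenerate and $\nabla\Phi_t$ is injective there. If $J$ is the set of all indices, then $\Phi_t$ is convex on this part.

In both cases there is at most one critical value on the part. Hence $\Phi_t$ has finitely many critical values in $U$. Moreover, for large $n$ the trajectory with code $w$ is a nondegenerate critical point of $\Phi_{t_n}$ in $U$, with value $c$.

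\medskip\noindent\emph{Step 3: the Conley index.}
We use the following standard facts from \cite{Con78}. An isolating neighborhood remains isolating for nearby flows, and the index is invariant under continuation. The empty set has trivial index. A nondegenerate critical point of a gradient flow has the index of a sphere. The index of a disjoint union is the wedge sum of the indices.

By \eqref{lyap}, the function $\Phi_{t_*}$ decreases strictly off $0$ along each of the fields
\[
-(1-\lambda)\nabla\Phi_{t_*}+\lambda Y,\qquad 0\le\lambda\le1 .
\]
So $\{0\}$ is the maximal invariant set in $U$ for all of them. Now add a small positive constant to the component of $Y$ at one gluing index. That coordinate then increases at a definite rate, and no invariant set is left in $U$. Thus $\{0\}$ has trivial index for the flow of $-\nabla\Phi_{t_*}$.

Fix $n$ so large that Step 2 applies and that $U$ is isolating for $-\nabla\Phi_t$ for all $t$ between $t_n$ and $t_*$. Since $\cL$ has measure zero, we can choose $a<c<b$ outside $\cL$ such that $c$ is the only critical value of $\Phi_{t_n}$ in $[a,b]$. Let $Z_t$ be the maximal invariant set of $-\nabla\Phi_t$ in
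\[
U_t=U\cap\{a\le\Phi_t\le b\}.
\]
The numbers $a$ and $b$ are not critical values of any $\Phi_t$. By compactness, the critical values stay a fixed distance away from them. Every orbit in $Z_t$ tends to the critical set in both directions of time. Therefore $U_t$ is an isolating neighborhood of $Z_{t'}$ for all $t'$ near $t$, and the index of $Z_t$ does not depend on $t$.

At $t=t_*$ we have $Z_t=\{0\}$, whose index is trivial. At $t=t_n$ the set $Z_t$ consists of the critical points at the level $c$, since no orbit can join two points at the same level. One of these points is nondegenerate. So the index has a sphere as a wedge summand, and is not trivial. This contradiction completes the proof. \qed

\section{Proof of Theorem~\ref{thm:examples}}\label{sec:ex}

In this section we again number only the collisions with arcs.

\subsection{A Criterion}

The following lemma is the invariant cone method of \cite{Woj86,Don91}, in the form that we need.

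\begin{lemma}\label{lem:cone}
Suppose that numbers $f_k,g_k>0$ can be attached to the collisions with arcs, as measurable functions of the phase point, so that
\begin{equation}\label{cone}
\frac1{f_k}+\frac1{g_k}=\frac2{d_k},\qquad \tau_k\ge f_k+g_{k+1}.
\end{equation}
Call a free segment \emph{strict} if its inequality is strict. Then the table has no conjugate points, and $H$ is negative definite along every periodic trajectory with a strict segment. If almost every trajectory has a strict segment, the table is hyperbolic.
\end{lemma}

\begin{proof}
Consider the cone of beams that arrive at the $k$-th collision with their focus at a distance in $[g_k,\infty]$ behind. By \eqref{mirror}, such a beam leaves with its focus at a distance in $[d_k/2,f_k]$ ahead. So it passes through a focus on the next free segment and arrives in the next cone. If the segment is strict, it arrives in the interior of that cone.

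A beam emitted from the previous collision point belongs to the cone, which gives Assumption II. Hyperbolicity follows from Wojtkowski's theorem \cite{Woj86}: if a measurable cone field is invariant, and almost everywhere is eventually mapped strictly into itself, then the Lyapunov exponent is positive almost everywhere. Finally,
\[
H=\sum_k\Big(\frac{(u_k+\eps_ku_{k+1})^2}{\tau_k}-\frac{u_k^2}{f_k}-\frac{u_{k+1}^2}{g_{k+1}}\Big),
\]
and each term is nonpositive by the Cauchy--Schwarz inequality. If $H(u)=0$, then $u$ vanishes at both ends of a strict segment. The vanishing of the next term gives $u=0$ at the next collision, and so on.
\end{proof}

Consider a chord of an arc, with end values $d$ and $d'$. Along the part of the arc that it cuts off, let $\vartheta$ be the angle from the chord to the tangent, and let $z\ge0$ be the distance to the line of the chord. Two integrations by parts give Wojtkowski's identity
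\begin{equation}\label{woj}
\tau=\int\rho\cos\vartheta\,d\vartheta=d+d'-\int z\,\rho''\,dr .
\end{equation}

\subsection{Proof of Part (b)}

Take $f_k=g_k=d_k$. By \eqref{woj}, a chord of an arc satisfies \eqref{cone} when $\rho''\le0$, and it is strict when $\rho''<0$. We check that all other free segments are strict.

In the convex hull of two discs, each arc lies outside the other closed disc. So a chord between the two arcs has $\tau>2\max(d,d')\geq d+d'$. By compactness the inequality $\tau>d+d'$ persists under $C^2$-small perturbations.

For a free segment with flat collisions, it suffices to show that a chord from a point $X$ of an arc to a flat side is longer than $d$. Let $a$ be the angle through which the arc turns between that side and $X$. This angle is bounded away from $2\pi$. The distance from $X$ to the line of the side is
\[
\int_0^a\rho\sin\vartheta\,d\vartheta=(1+o(1))\,\rho(X)(1-\cos a),
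\]
where $o(1)$ tends to $0$ with the size of the perturbation. The disc of diameter $\rho(X)$ that is internally tangent at $X$ extends beyond $X$ toward that line by only $\frac12\rho(X)(1-\cos a)$. So it misses the line when $a>0$. Its chord along the trajectory has length $d$, and this proves the claim.

Almost every trajectory of a squash-type stadium meets an arc. Part (b) now follows from Lemma~\ref{lem:cone}.

\subsection{Proof of Part (a)}

Scale so that $|\rho-1|$, $|\rho'|$ and $|\rho''|$ are at most $\delta$ on both arcs. We write $C$ for absolute constants. A \emph{series} is a maximal string of collisions with one arc, with no other collisions in between. The period two trajectory that joins the two ends of an arc plays no role in Assumptions II--IV, and we leave it aside.

\emph{A series moves monotonically along its arc.} Take an interior point of an arc, at which the tangent has turned by $a\in(0,\pi)$. The flat sides belong to a rectangle, so the distance from this point to the line through the ends of the arc is
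\[
\int_0^a\rho\cos\vartheta\,d\vartheta=-\int_a^\pi\rho\cos\vartheta\,d\vartheta=(1+O(\delta))\sin a .
\]
Hence the normal at this point crosses that line near the midpoint of the two ends, and it does not meet the arc again. The two neighbors of an intermediate collision in a series lie on opposite sides of its normal. This proves monotonicity.

\emph{Estimates along a series.} Consider a series with $m\ge2$ collisions. Let $\theta_k$ be the angle between the trajectory and the tangent, oriented along the series. Between two collisions the arc turns by $\theta_k+\theta_{k+1}$, and these angles add up to at most $\pi$. The identity $\int_{-\theta_k}^{\theta_{k+1}}\rho\sin\vartheta\,d\vartheta=0$ gives
\[
|\theta_{k+1}-\theta_k|\le C\delta(\theta_k+\theta_{k+1})^2 .
\]
So all $\theta_k$, and all $d_k=\rho_k\sin\theta_k$, are comparable to $\theta=\theta_1$, and $m\theta\le C$. By \eqref{woj}, the numbers $\Delta_k=\tau_k-d_k-d_{k+1}$ satisfy $|\Delta_k|\le C\delta\theta^3$.

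Put $g_1=d_1$. Define $f_k$ by \eqref{mirror}, and put $g_{k+1}=\tau_k-f_k$ for $k<m$. The differences $\zeta_k=g_k-d_k$ satisfy
\[
\zeta_1=0,\qquad d_k-f_k=\frac{\zeta_kd_k}{d_k+2\zeta_k},\qquad \zeta_{k+1}=\frac{\zeta_kd_k}{d_k+2\zeta_k}+\Delta_k .
\]
For small $\delta$, induction gives $|\zeta_k|\le C\delta k\theta^3$. Indeed, this bound implies $|\zeta_k|/d_k\le C\delta\theta$. So each step multiplies $|\zeta_k|$ by at most $1+C\delta\theta$ before $\Delta_k$ is added, and there are at most $C/\theta$ steps. Therefore all $f_k$ and $g_k$ are positive, and $f_m\le d_m+C\delta$. For a series with one collision, put $f_1=g_1=d_1$.

\emph{Segments between series.} The flat sides are parallel, so a free segment between two series joins different arcs. It satisfies $\tau\ge d+d'+c_0$, where $c_0>0$ does not depend on small $\delta$. For $\tau\ge4$ this is clear. For $\tau\le4$ it follows by compactness from the inequality $\tau>2\max(d,d')$ in the unfolded circular stadium.

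So these segments are strict when $\delta$ is small, and \eqref{cone} holds along all free segments. Almost every trajectory of a stadium meets both arcs. Lemma~\ref{lem:cone} now gives (a). \qed

\end{document}
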